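\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Exact Asymptotics of the Effective Diffusivity\\ in a Random Planar Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A particle is carried by a steady random incompressible flow in the plane and has a small molecular diffusivity $\eps$. The stream function interpolates independent symmetric values on the triangular lattice. We prove that the effective diffusivity divided by $\eps^{3/13}$ converges to a positive limit, and we compute the limit up to one universal factor. This factor is determined by a boundary layer equation on the scaling limit of near-critical percolation.
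\end{abstract}

\section{Introduction}

Attach independent identically distributed random variables $\omega_x$ to the sites of the triangular lattice with unit mesh. Assume that they are bounded and symmetric, and have a density which is continuous at the origin and takes the value $\varrho>0$ there. Let $H$ equal $\omega_x$ at the sites and be affine on each triangle. A uniform random shift of the lattice makes $H$ stationary. We study the equation
\begin{equation}\label{sde}
dX_t=J\nabla H(X_t)\,dt+\sqrt{2\eps}\,dW_t,\qquad X_t\in\R^2,
\end{equation}
where $J$ is the rotation by $\pi/2$ and $W_t$ is a planar Brownian motion. Since $H$ is bounded, $c^{-1/2}X_{ct}$ converges as $c\to\infty$ to a Brownian motion \cite{Os}. By symmetry its covariance is $2D(\eps)I$. The question is how the effective diffusivity $D(\eps)$ behaves as $\eps\to0$.

For periodic cellular flows, $D(\eps)/\sqrt\eps$ has a limit. Fannjiang and Papanicolaou \cite{FP1} proved this under symmetry assumptions, and Koralov \cite{Ko} proved it in general. The limit is governed by the boundary layer equation of Childress \cite{Ch}, a heat equation on the graph of separatrices (see also \cite{NPR}).

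The random flow has no lattice of separatrices. Isichenko, Kalda and their coauthors \cite{IK,Is} argued that transport takes place in a layer $\{|H|\le h\}$, whose long streamlines have diameter $h^{-4/3}$ and length $h^{-7/3}$. Equating the time of one revolution with the time $h^2/\eps$ needed to cross the layer, they predicted $D(\eps)\approx h\approx\eps^{3/13}$. This is the $10/13$ law for $D/\eps$ as a function of the P\'eclet number. It also appears in the theory of the quantum Hall effect \cite{SH}, and it agrees with simulations \cite{Zh}. Fannjiang and Papanicolaou \cite{FP2} derived the exponent from variational principles, assuming unproved properties of the level lines. We know of no published unconditional proof of the exponent, and of no proof, even a conditional one, that $D(\eps)/\eps^{3/13}$ converges. Our result is the following.

\begin{theorem}\label{main}
Let $a,b,c$ be independent copies of $|\omega_0|$, and put
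\[
m=\frac2{\sqrt3}\,\E\Big[a\Big(\frac{a+b}{a+c}+\frac{a+c}{a+b}-1\Big)\Big].
\]
There is a constant $c_*\in(0,\infty)$, independent of the law of $\omega_0$, such that
\[
D(\eps)=(c_*+o(1))\,\varrho^{-7/13}(m\eps)^{3/13}\qquad\text{as }\eps\to0.
\]
\end{theorem}

\noindent{\bf Remark} Equivalently, this is the asymptotics of the effective conductivity of the Hall medium $\eps I-HJ$. We characterize $c_*$ by a cell problem (see the end of Section \ref{s5}), but have no closed formula for it. The triangular lattice is needed for the percolation results that we quote.
\medskip

Here is the plan of the proof. At the scale $h^{-4/3}$ the zero level lines converge to the loops of $\mathrm{CLE}_6$. As the level $\lambda=H/h$ varies, the loops reconnect at a dense Poisson set of saddles. This picture is due to Camia, Fontes and Newman \cite{CFN} and to Garban, Pete and Schramm \cite{GPS2}; the loops at a fixed level were recently constructed by Yao \cite{Yao}. On this network we use the boundary layer coordinates $(\theta,\lambda)$ of \cite{Ch,Ko}. Every limit of the correctors gives a solution of $\partial_\theta w+\partial_\lambda^2w=0$, and the limit of $D(\eps)/h$ can be read off from its growth at infinity. The theorem thus reduces to a uniqueness statement.

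The main difficulty is that the saddles are dense, so that one cannot simply integrate by parts. We show that finitely many saddles can be marked so that the others only create short detours. The detours have small density at every scale, both near the marked saddles and near most other points. A Whitney-type interpolation across them then gives the energy identity.

Section \ref{s2} describes the limiting network. Section \ref{s3} contains estimates on the correctors, and in Section \ref{s4} we pass to the limit. Uniqueness and Theorem \ref{main} are proved in Section \ref{s5}. Three lemmas on percolation are left to Section \ref{s6}.

\section{Construction of the Limiting Network}\label{s2}

Put
\[
\eta=(\eps m\varrho^2)^{4/13},\quad h=\eta^{3/4}/\varrho,\quad \kappa=\eps/h,\quad \psi(x)=H(x/\eta)/h,\quad d(\eps)=D(\eps)/h .
\]
We must show that $d(\eps)\to c_*$. From now on the lattice has mesh $\eta$. We write $B(x,r)$ for a disc, and $B_r=B(0,r)$.

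The {\it length} of a set of triangles is $\eta^{7/4}$ times their number. For a triangle $T$, let $m_T(\lambda)$ be the integral of $|\nabla H|$ over the segment $\{H=h\lambda\}$ of the unscaled triangle. Then $m_T(\lambda)\le C$ and
\begin{equation}\label{len}
\kappa\int_{T\cap\{\psi=\lambda\}}|\nabla\psi|\,dl=\eta^{7/4}m_T(\lambda)/m .
\end{equation}
If the values at the vertices are $\pm(a,-b,-c)$, then $m_T(0)$ is the random variable whose mean defines $m$. So, given the signs of all sites, $m_T(0)$ has mean $m$ for each $T$ crossed by the zero level.

When the sites are colored black and white, an {\it interface} is a sequence of triangles joined along bichromatic edges, oriented with black on the right. Coloring $\{\psi>\lambda\}$ black gives the streamlines of level $\lambda$. Those of level zero are called {\it critical}.

Fix $\Lambda\ge1$. A site is {\it grey} if $|\psi|\le\Lambda$ there, which has probability $(2\Lambda+o(1))\eta^{3/4}$. In a {\it coloring}, grey sites receive arbitrary colors, and any other site is black exactly when $\psi>0$. The {\it star} of a site consists of the six triangles containing it. {\it Arms} of a site are disjoint pieces of interfaces which start on the boundary of its star and stay outside the star. A triangle has {\it two arms to distance $r$} if in some coloring it lies on an interface reaching distance $r$ from it.

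We use the following known facts. In all of them the exact powers come from the sharp arm asymptotics of \cite[Theorems 1.2 and 1.3]{DGLZ}.

(P1) For $j=2,4,6$ and $\eta\le r\le R\le1$, the probability that in some coloring $j$ disjoint pieces of interfaces cross a given annulus with radii $r,R$ is at most $C_\Lambda(r/R)^{(j^2-1)/12}$ \cite[Proposition 1.3]{GPS3}.

(P2) The probability that a component of $\{\psi>1\}$ or $\{\psi<-1\}$ of diameter at least $R$ meets $B_1$ is at most $Ce^{-cR}$, uniformly in small $\eps$ \cite[Section 7]{No}.

(P3) The critical loops converge, modulo parametrization, to the locally finite ensemble $\mathrm{CLE}_6$ \cite{CN}. For dyadic $r$, call a site $r$-important if it has four alternating monochromatic paths to the boundary of the tripled dyadic $r$-square containing it. Jointly with the loops, $\eta^{3/4}$ times the counting measure of these sites converges to a measure $\nu_r$, which is a function of the loops \cite[Section 2.3 and Theorem 4.3]{GPS1}.

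(P4) The critical chordal interface in a disc, parametrized by length, converges to $\mathrm{SLE}_6$ parametrized by a fixed multiple of its $7/4$-dimensional Minkowski content \cite[Theorem 1.4]{HLS}.

We now define the network $S$. Parametrize the loops of $\mathrm{CLE}_6$ as in (P4). Let $\Sigma$ be the disjoint union of the parameter circles, $\mu=d\theta$ the Lebesgue measure on it, and $\pi:\Sigma\to\R^2$ the parametrization. The {\it saddles} are the points $(x,s)$ of a Poisson process on $\R^2\times(0,\infty)$ with intensity $(\sup_r\nu_r)\otimes2\,ds$. Two strands pass through each saddle. Its {\it label} is $s$ if they lie to the right of each other, and $-s$ otherwise.

For a finite set $N$ of saddles and $\lambda\in\R$, a {\it $(\lambda,N)$-orbit} moves on $\Sigma$ with unit speed, and changes strands at those saddles of $N$ whose labels lie between $0$ and $\lambda$. The next three lemmas are proved in Section \ref{s6}.

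\begin{lemma}\label{conv}
The network $S$ is well defined and is mixing under the translations by $\Z^2$. Along any sequence $\eps\to0$ it can be coupled with the fields $\psi$ so that the following hold almost surely.

(a) The critical loops, parametrized by length, converge to the loops of $S$.

(b) Each saddle is a limit of sites, with convergence of the values of $\psi$ to the label and of the two passage times. For all $\Lambda,L,r$, the sites approximating some finite set of saddles eventually include all grey sites in $B_L$ with four critical arms to distance $r$.

(c) In the critical coloring, flip the sites approximating those saddles of $N$ whose labels lie between $0$ and $\lambda$. The resulting interfaces converge to the $(\lambda,N)$-orbits.
\end{lemma}

\begin{lemma}\label{hold}
There is $c_0>0$ with the following property. For every $L$, all small $R$, and then all small $\eps$, with probability at least $1-R$ every piece of a critical interface in $B_L$ of diameter at least $R$ has length at least $c_0R^2$.
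\end{lemma}

By the Borel--Cantelli lemma, there is therefore a random $A_L<\infty$ such that
\begin{equation}\label{holder}
\operatorname{diam}\pi(I)\le A_L\,\mu(I)^{1/2}\quad\text{for every interval $I\subset\Sigma$ with }\pi(I)\subset B_L .
\end{equation}

The next lemma is the main geometric statement. In it a triangle is identified with its center when it serves as the center of a disc, and $C$ depends only on $\Lambda$ and $L$.

\begin{lemma}\label{red}
Fix $\Lambda,L$ and $\gamma>0$. Take a dyadic $\delta$, then $r$, and then $\eps$ sufficiently small. With probability at least $1-\gamma$ there are a set of grey sites in $B_{L+1}$, called marked, a set of triangles, called stable, and a subset of the latter, called clear, with the following properties.

(a) Marked sites are at distance at least $r$ from each other. Each has four critical arms to distance $r/2$, and in no coloring six arms to distance $r/10$. Triangles within $10\eta$ of a marked site are clear. A stable triangle in $B_L$ has no unmarked grey vertex.

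(b) The unstable triangles have total length at most $C\delta^{1/5}$. If $z$ is clear, those in $B(z,3R)$ have length at most $C\delta^{1/5}R^2$ for every $R>0$. The triangles which are not clear and have two arms to distance $\delta^{1/2}$ have length at most $\delta^{1/50}$.

(c) A connected set of unstable triangles has diameter at most $100\delta$. If it meets $B(z,R)$ with $z$ clear, it lies in $B(z,1.1R)$.

(d) Let two colorings agree at the marked sites. Suppose an interface of the first goes inside $B_L$ from a stable triangle $a$ to a stable triangle $b$. Then an interface of the second goes from $a$ to $b$ through the same stable triangles, in the same order.

(e) If a circuit of sites with $\psi\ge-\Lambda$ in $B_L\setminus B_1$ surrounds the origin, then within distance $100\delta$ of it there is a surrounding circuit each site of which is marked or has $\psi>\Lambda$.
\end{lemma}

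Let $\Sigma_\Lambda\subset\Sigma$ consist of the loops which are joined to a loop of diameter greater than $\Lambda^{-4/3}$ by a finite, possibly empty, chain of saddles with labels in $(-\Lambda,\Lambda)$. Flipping the sites of a shortest chain merges its loops. Hence the triangles approximating $\Sigma_\Lambda$ have, apart from length $o(1)$ on each loop, two arms to distance $\Lambda^{-4/3}/3$. After a dilation by $\Lambda^{4/3}$, the window $\Lambda$ becomes the window $1$, so (P1) applies with an absolute constant. By Fatou's lemma,
\begin{equation}\label{size}
\E\,\mu(\Sigma_\Lambda\cap\pi^{-1}B_L)\le C_L\Lambda^{1/3}.
\end{equation}

\begin{lemma}\label{redlim}
Almost surely, for all integers $\Lambda,L$ there are arbitrarily small $\delta$ for which the following holds. There are a finite set $M$ of saddles with labels in $(-\Lambda,\Lambda)$, and closed sets $G\subset K\subset\Sigma$ with $\pi^{-1}M\subset G$, such that:

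(a) $\mu(\Sigma\setminus K)\le C\delta^{1/5}$ and $\mu(\Sigma_\Lambda\setminus G)\le\delta^{1/50}$.

(b) Let $N\supset M$ be finite, let $|\lambda|<\Lambda$, and let $a,b\in K$ not lie over saddles. If the $(\lambda,M)$-orbit goes from $a$ to $b$ inside $B_{L-1}$, then the $(\lambda,N)$-orbit goes from $a$ to $b$ inside $B_L$. Up to a countable set, both contain the same points of $K$. If the former lies in $B(\pi z,R)$ with $z\in G$, then the part of the latter outside $K$ has measure at most $C\delta^{1/5}R^2$.
\end{lemma}

\noindent{\bf Proof:} Use the coupling of Lemma \ref{conv}. With probability at least $1-\gamma$, the event of Lemma \ref{red} occurs for infinitely many $\eps$. By Lemmas \ref{red}(a) and \ref{conv}(b), along a subsequence the marked sites approximate a fixed finite set $M$. Along a further subsequence, the parameters of the stable and of the clear triangles converge on each loop in the Hausdorff sense. Call the limits $K$ and $G$.

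A point outside $K$ is eventually unstable, and a point outside $G$ is eventually not clear. So the bounds in Lemma \ref{red}(b) pass to the limit by Fatou's lemma. To get (b), approximate $a,b$ by stable triangles, and apply Lemma \ref{red}(c),(d) to the two colorings of Lemma \ref{conv}(c). Finally, let $\gamma$ run through a summable sequence. \qed

\section{The Oscillation of the Correctors}\label{s3}

Fix a unit vector $p$. Let $u$ be the solution of $\operatorname{div}((\kappa I-\psi J)\nabla u)=0$ whose gradient is stationary, square integrable and of mean $p$. As in planar duality \cite{Dy}, we introduce the conjugate function $v$ by
\begin{equation}\label{cr}
\nabla v=\psi\nabla u+\kappa J\nabla u .
\end{equation}
Put $U=(u,v)$, with $U(0)=0$, and $\En(A)=\kappa\int_A|\nabla u|^2$. The homogenized matrix of $\kappa I-\psi J$ is $d(\eps)I$. Indeed, it commutes with the rotation by $\pi/3$, and the change $\psi\to-\psi$ transposes it. Therefore
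\begin{equation}\label{means}
\E\nabla u=p,\qquad \E\nabla v=d(\eps)Jp,\qquad \E\,\En(A)=d(\eps)|A| .
\end{equation}
For fixed $\eps$, both components of any $H^1$ solution of (\ref{cr}) solve uniformly elliptic equations in divergence form. They are continuous and obey the maximum principle.

The function $w=v-\psi u$ satisfies $\nabla w=\kappa J\nabla u-u\nabla\psi$. Along a streamline, $dw=\kappa\,\partial_nu\,dl$, where $n=\nabla\psi/|\nabla\psi|$. Suppose that for each $\lambda$ a set $P_\lambda\subset A\cap\{\psi=\lambda\}$ is covered by triangles of total length $\ell$. By (\ref{len}) and the coarea formula,
\begin{equation}\label{flux}
\int_{-\Lambda}^\Lambda d\lambda\int_{P_\lambda}\kappa|\nabla u|\,dl\le C(\Lambda\,\ell\,\En(A))^{1/2}.
\end{equation}

Call a triangle $T$ crossed by the zero level {\it $\iota$-regular} if $|H|\ge\iota$ at its vertices. For $|\lambda|<\iota/h$, parametrize the segment $T\cap\{\psi=\lambda\}$ linearly, in the direction of the flow, by $\theta\in[0,\eta^{7/4}]$. The lines $\theta=\mathrm{const}$ are called {\it transversals}. Put $g=\partial_\theta w$. Then
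\begin{equation}\label{g}
\iint_Tg^2\,d\theta d\lambda\le C\En(T),
\end{equation}
\begin{equation}\label{tr}
\iint_{T,\ |\lambda|\le\Lambda}\big(|\partial_\lambda u|^2+\kappa^{-2}|\partial_\lambda w+u|^2\big)\,d\theta d\lambda\le C_\iota\En(T),
\end{equation}
\begin{equation}\label{ibp}
\Big|\iint_T\Big(\varphi g+\frac{m_T(\lambda)}m\varphi'u\Big)d\theta d\lambda\Big|\le C_{\iota,\varphi}\,h\,\eta^{7/4}\sup_T|u|,\qquad\varphi\in C_0^\infty(\R).
\end{equation}
The first bound follows from (\ref{len}). For the second, note that $|\partial_\lambda x|\le C_\iota h\eta$, that $dx$ is comparable to $h\eta^{1/4}d\theta d\lambda$, and that $\kappa=h\eta^{7/4}/m$. For the third, write $\iint_T\varphi g=\kappa\int_T\varphi(\psi)\nabla u\cdot\nabla\psi$ and integrate by parts. We have $\Delta\psi=0$ in $T$, and the boundary term is at most $C_{\iota,\varphi}\kappa\sup|u|$.

\begin{lemma}\label{plat}
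Let $U$ solve (\ref{cr}) in a disc $B$, and let $\mathcal C$ be a component of $\{\psi>2\}$. For $t\in[1,2]$ let $V_t$ be the component of $\{\psi>t\}$ containing $\mathcal C$, with its holes filled. If $\overline V_1\subset B$ and the streamlines $\partial V_t$ have length at most $\ell$, then
\[
\osc_{\mathcal C}U\le C(1+\ell)^{1/2}\En(B)^{1/2}.
\]
The same holds with $-\psi$ in place of $\psi$ in the definition of $\mathcal C$ and $V_t$.
\end{lemma}

\noindent{\bf Proof:} The function $\Theta=1+\int_1^2 1_{V_t}dt$ is Lipschitz. It equals $\psi$ on the union of the curves $\partial V_t$, and $\nabla\Theta=0$ almost everywhere else. By (\ref{len}), $\kappa\int|\nabla\Theta|^2\le C\ell$. Take $\zeta\in C_0^\infty(1,3/2)$ with integral one, and a primitive $Z$ of $\zeta$. Then $\zeta(\Theta)d\psi=d\Psi$, where $\Psi=Z(\Theta)+\zeta(\Theta)(\psi-\Theta)$.

Let $b$ be the oscillation of $u$ on $V_{3/2}$, and assume $b>0$. Let $f$ increase from $0$ to $1$ on the middle third of the range of $u$ on $V_{3/2}$, with $|f'|\le C/b$ and $|f''|\le C/b^2$. By the maximum principle, the annulus $V_1\setminus\overline V_{3/2}$ is crossed by a polygonal arc near which $f(u)=0$, and by another near which $f(u)=1$. Let $Q$ be a quadrilateral between them. By Stokes' formula, $|\int_Qd\Psi\wedge df(u)|=1$.

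The function $\chi=\zeta(\Theta)f'(u)$ belongs to $H^1_0(Q)$, so $\int_Qd\chi\wedge dv=0$. By (\ref{cr}),
\[
1=\Big|\int_Q\chi\,d\psi\wedge du\Big|=\kappa\Big|\int_Q\nabla\chi\cdot\nabla u\Big|\le\frac{C\En(B)}{b^2}+\frac{C(\ell\En(B))^{1/2}}b .
\]
This bounds $b$. By (\ref{flux}), for some $t\in(3/2,2)$ the oscillation of $w=v-tu$ on $\partial V_t$ is at most $C(\ell\En(B))^{1/2}$. The maximum principle for $v$ in $V_t$ finishes the proof. \qed

\begin{lemma}\label{good}
For every $\gamma>0$ there are $R$ and $C_\gamma$ such that, for all small $\eps$, the following event has probability at least $1-\gamma$: every solution of (\ref{cr}) in $B_{5R}$ satisfies $\osc_{B_R}U\le C_\gamma\En(B_{5R})^{1/2}$.
\end{lemma}

\noindent{\bf Proof:} Each event used below has probability at least $1-\gamma/10$. By (P2), choose $R\ge10$ so that all components of $\{\psi>1\}$ and $\{\psi<-1\}$ meeting $B_{4R}$ have diameter less than $R/2$. Then a circuit of sites with $\psi\ge-2$ surrounds the origin in $B_{3R}\setminus B_{2R}$. Apply Lemma \ref{red} with $\Lambda=2$ and $L=5R$, and take the circuit given by part (e). It passes through at most $CR^2/r^2$ marked sites. Between them it lies in components of $\{\psi>2\}$.

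Let $x$ be a marked site at which the circuit passes between distinct components $\mathcal C$ and $\mathcal C'$. We shall link them. Color all grey sites white. The loop separating $\mathcal C$ from $x$ and the loop separating $\mathcal C'$ from $x$ are distinct. Each separates $\mathcal C$ from $\mathcal C'$, and so leaves $B(x,r/2)$. Since $x$ does not have six arms, turning $x$ black produces an interface which arrives at the star of $x$ along the first loop and leaves along the second. Cut each of these two arms at its first stable triangle beyond distance $r/5$. By Lemma \ref{red}(c), the cut arms lie in $B(x,r/4)$.

Now turn all unmarked grey sites black. By Lemma \ref{red}(c),(d), the stable triangles of both arms still lie on one piece of interface in $B(x,r/2)$. Its white side contains no grey site. It therefore lies in one component $\mathcal C''$ of $\{\psi<-2\}$, of diameter at least $r/6$. Thus each stable triangle of the first arm joins $\mathcal C$ to $\mathcal C''$, and each one of the second arm joins $\mathcal C''$ to $\mathcal C'$.

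If instead we give the unmarked grey sites their critical colors, each arm becomes a piece of a critical interface of diameter at least $r/6$, with the same stable triangles. By Lemmas \ref{hold} and \ref{red}(b), these triangles have length at least $cr^2$, provided $\delta$ is small. Choose $\iota$ so small that at least half of them are $\iota$-regular. This is possible by (P1), since the absolute values of the $\omega_x$ are independent of their signs. By (\ref{tr}), each arm then has a transversal from level $-2$ to level $2$ on which $\osc U\le C_\iota r^{-1}\En(B_{5R})^{1/2}$.

We have obtained a closed curve around $B_R$, covered by boundedly many such transversals and components of diameter at least $r/6$. By (P1), the triangles of $B_{5R}$ with two arms to distance $r/20$ have bounded total length with high probability. So Lemma \ref{plat} applies to all the components with a common $\ell$. Add the oscillations along the curve and use the maximum principle. \qed

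\begin{lemma}\label{mom}
Let $O(y)$ be the oscillation of $U$ on $B(y,1)$. For small $\eps$,
\[
C^{-1}\le d(\eps)\le C,\qquad \E\,O(y)^{3/2}\le C .
\]
\end{lemma}

\noindent{\bf Proof:} Condition on the shift of the lattice. Call $y\in R\Z^2$ good if the event of Lemma \ref{good} holds around $y$. These events have a range of dependence which, in units of $R$, does not depend on $\gamma$. If $\gamma$ is small, the Peierls argument gives a circuit of good points around $B_1$ within a radius $\mathcal R$ with an exponential tail. By the maximum principle,
\[
O(0)\le C\sum_{y\in R\Z^2}1_{\{|y|\le\mathcal R\}}\En(B(y,5R))^{1/2}.
\]
H\"older's inequality and (\ref{means}) give $\|O(0)\|_{3/2}\le Cd(\eps)^{1/2}$. Comparing with the mean increments of $u$ and $v$ in (\ref{means}), we get $\max(1,d(\eps))\le Cd(\eps)^{1/2}$. \qed

\section{The Limit of the Correctors}\label{s4}

Fix an increasing sequence of finite sets $N_k$, measurable with respect to $S$, which exhausts the saddles. Let $w$ be a measurable function of $S$ and of $(z,\lambda)\in\Sigma\times\R$, locally of class $H^2$ in $\lambda$. Put
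\[
u=-\partial_\lambda w,\qquad g=\partial_\lambda u,\qquad v=w+\lambda u .
\]
If the $(\lambda,N_k)$-orbit goes from $a$ to $b$ within time $L$ and inside $B_L$, put
\[
\Delta_k(a,b,\lambda)=w(b,\lambda)-w(a,\lambda)-\int g(\cdot,\lambda)\,d\mu,
\]
the integral being over the orbit up to its first visit to $b$. Otherwise put $\Delta_k=0$. We call $w$ a {\it solution with slopes} $(p,q)\in\R^2\times\R^2$ if:

(A) $g$ commutes with the translations of $S$ by $\Z^2$, and $\E\iint_{\pi^{-1}B_1\times\R}g^2<\infty$.

(B) For all $\Lambda,L$ and any two loops $\Gamma,\Gamma'\subset\Sigma$, the norm of $\Delta_k$ in $L^1(\Gamma\times\Gamma'\times(-\Lambda,\Lambda))$ tends to zero in probability as $k\to\infty$.

(C) $L^{-1}\operatorname{ess\,sup}_{\pi^{-1}B_L\times\R}\,(|u-p\cdot\pi|+|v-q\cdot\pi|)\to0$ in probability as $L\to\infty$.

Condition (B) is the equation $\partial_\theta w+\partial_\lambda^2w=0$ together with the gluing rule at the saddles. The solutions form a linear space, whose definition does not involve the law of $\omega_0$.

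\begin{lemma}\label{exist}
If $\eps_n\to0$ and $d(\eps_n)\to d$, then for every unit vector $p$ there is a solution with slopes $(p,dJp)$.
\end{lemma}

\noindent{\bf Proof:} Use the coupling of Lemma \ref{conv}. Identify each loop with its approximating loop by a linear change of time. The functions of Section \ref{s3} become functions $w_n,u_n,g_n$ on $\Sigma\times\R$. We set them to zero for $|\lambda|\ge h^{-1/2}$ and on triangles that are not $\sqrt h$-regular. We also set them to zero on a loop unless its approximation is within distance one and has the same length up to a factor of two. On each loop, the fraction of triangles that are not $\iota$-regular is small in probability, uniformly in large $n$, when $\iota$ is small.

Enumerate the loops measurably. Restrict to one loop, to the event that it lies in $B_j$ and has length at most $j$, and to $|\lambda|\le j$. On this set, by (\ref{g}) and Lemma \ref{mom}, $g_n$ is bounded in $L^2$ and $w_n,u_n$ are bounded in $L^{3/2}$. Pass to a subsequence along which they converge weakly on all such sets, and along which $U_n(y)$ and $O_n(y)$ converge weakly for $y\in\Z^2$. Let $w,u,g,U(y),O(y)$ be the conditional expectations of the limits given $S$.

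\medskip
Step 1: condition (B). Apply Lemma \ref{red} in $B_{L+1}$. For large $k$ and then large $n$, with high probability the marked sites are among those approximating $N_k$. Let the $(\lambda,N_k)$-orbit go from $a$ to $b$. Except for a set of $(a,b,\lambda)$ of measure $o(1)$, the interface of Lemma \ref{conv}(c) does the same. If $a$ and $b$ are stable, then by Lemma \ref{red}(d) the true streamline of level $\lambda$ goes from $a$ to $b$ through the same stable triangles.

In a regular triangle the increment of $w_n$ is $\int g_nd\theta$. The remaining parts of the orbit and of the streamline have length at most $C\delta^{1/5}+o(1)$. By (\ref{flux}) and (\ref{g}), the defect $\Delta_k^n$ formed with $w_n,g_n$ satisfies, for such pairs of stable regular points,
\[
\int_{-\Lambda}^\Lambda|\Delta^n_k(a,b,\lambda)|\,d\lambda\le C(\delta^{1/10}+o(1))\,\En_n(B_{L+2})^{1/2}.
\]
The other pairs have measure $O(\delta^{1/5})+o(1)$. For all pairs the integral is at most $C\sup_{B_{L+2}}|U_n|+C\En_n(B_{L+2})^{1/2}$, which is bounded in $L^{3/2}$. Hence
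\[
\lim_{k\to\infty}\limsup_{n\to\infty}\E\big[\|\Delta_k^n\|_{L^1};\ \mu(\Gamma),\mu(\Gamma')\le j\big]=0 .
\]
For fixed $k$ the defect is a linear, $S$-measurable function of $(w_n,g_n)$ which involves finitely many loops. Weak lower semicontinuity and Jensen's inequality give (B).

\medskip
Step 2: the derivatives in $\lambda$. The relation $\partial_\lambda w=-u$ follows from (\ref{tr}), on letting $n\to\infty$ and then $\iota\to0$. To prove $g=\partial_\lambda u$, sum (\ref{ibp}) over an interval of a loop. The errors add up to $O(h)$. It remains to replace $m_T/m$ by $1$ in the integral of $(m_T(0)/m)f_n(\theta)$, where $f_n=\int\varphi'u_nd\lambda$.

The functions $f_n$ are bounded in probability in the uniform norm, and differ from $\int\varphi''w_nd\lambda$ by $o(1)$ in $L^1$. Suppose that $\theta$ and $\theta+t$ are stable and regular, with no marked site between them. Lemma \ref{red}(d) and (\ref{flux}) give
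\[
\int_{-\Lambda}^\Lambda|w_n(\theta+t,\lambda)-w_n(\theta,\lambda)|\,d\lambda\le C(t+\delta^{1/5})^{1/2}\En_n(B_{L+2})^{1/2}.
\]
The other $\theta$ have measure at most $C\delta^{1/5}+C_rt+o(1)$. So, in probability, $f_n$ is close in $L^1$ to its averages over intervals of a small fixed length, uniformly in large $n$. Given the signs, the $m_T(0)$ are bounded, have mean $m$, and are independent for triangles without a common vertex. Their averages over those intervals tend to $m$ by Chebyshev's inequality. Thus $\iint(\varphi g_n+\varphi'u_n)\to0$ in probability. By uniform integrability, $g=\partial_\lambda u$.

\medskip
Step 3: condition (A). The bound follows from (\ref{g}) and (\ref{means}). Let $S_n$ be the discrete network, consisting of the critical loops and of the important sites with their values. Let $\xi_n$ be a function of the $n$-th field, bounded in $L^{3/2}$, and let $\xi$ be its weak limit conditioned on $S$. Then $\E\xi f(S)=\lim\E\xi_nf(S_n)$ for bounded continuous $f$. The right side does not depend on the coupling, and does not change when $\xi_n$ and $f$ are translated together. So the translates of $\xi_n$ produce the translates of $\xi$. Applying this to the integrals of $g_n$ against continuous test functions of $\lambda$ and of the loop rooted at $z$, we get (A). In the same way, $O(y)$ and the increments of $U(y)$ are stationary functions of $S$.

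\medskip
Step 4: condition (C). We combine the maximum principle with a grid, as in \cite{BB}. Let $Q$ be a square with integer vertices, $y$ a vertex, and $\pi z$ an interior point. The inequality
\[
|(u,v)(z,\lambda)-U(y)|\le C\sum_{y'\in\partial Q\cap\Z^2}O(y')
\]
holds before the limit, and survives weak limits and conditioning. Fix $j$, and cover $B_L$ by the interiors of $O(j^2)$ squares of side $2l$ with vertices in $l\Z^2$, where $l=\lceil L/j\rceil$. Since $S$ is mixing, the ergodic theorem applies along every lattice direction. As $L\to\infty$, with probability tending to one all the sums above are at most $Cl$. By (\ref{means}), $U(y)=(p\cdot y,\,dJp\cdot y)+o(L)$ at all the vertices. The expression in (C) is then at most $C/j$, and $j$ is arbitrary. \qed

\section{The Asymptotics of the Effective Diffusivity}\label{s5}

The next lemma replaces integration by parts on the network. In it $w,u,g$ take values in $\R^3$, and each component of $w$ is a solution.

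\begin{lemma}\label{chain}
Almost surely the following holds for every integer $L\ge2$ and every smooth $F:\R^3\to\R$. Suppose that for each $x\in\partial B_{3L}$ the function $F$ vanishes on a convex set containing the essential range of $u$ on $\pi^{-1}B(x,1)\times\R$. Then
\[
\iint_{\pi^{-1}B_{3L}\times\R}F''(u)[g,g]\,d\mu\,d\lambda=0 .
\]
\end{lemma}

\noindent{\bf Proof:} Choose $L'$ so that all loops meeting $B_{4L}$ lie in $B_{L'-1}$. By (C), $u$ and $v$ are bounded over $B_{L'}$, so we may assume that $F$ has compact support. Pass to a subsequence of $k$ along which (B) holds almost surely. Fix $\Lambda$, and write $\|\cdot\|$ for the norm of $L^2(-\Lambda,\Lambda)$. Take $\delta,M,G,K$ from Lemma \ref{redlim} for $\Lambda,L'$. Constants may be random, but do not depend on $\delta$.

Let $\Sigma'\subset\Sigma_\Lambda$ consist of the finitely many loops which meet $B_{3L}$ and are joined by a possibly empty chain of saddles of $M$ to a loop of diameter greater than $\Lambda^{-4/3}$. Cut these loops at $\pi^{-1}M$. Cut each loop which avoids $M$ at a point of $G$; such a point exists when $\delta$ is small. We get finitely many arcs $I$ with endpoints in $G$. By Lemma \ref{redlim}(a),
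\[
e:=\int_{(\pi^{-1}B_{L'}\setminus K)\cup(\Sigma'\setminus G)}\|g\|^2d\mu\to0\quad\text{as }\delta\to0 .
\]

Step 1: increments along an arc. Along a further subsequence, $\Delta_k(a,b,\cdot)\to0$ in $L^1$ for almost all $a<b$ in $K\cap I$. The defect is additive along the arc. So this holds for all pairs in a subset $K'$ of full measure in $K\cap I$. We may assume that $\partial_\lambda^2w=-g$ at each point of $K'$.

Identify $I$ with an interval starting at $0$, and put $Y(\theta)=w(\theta)-\int_{K\cap[0,\theta]}g$. Let $a<b$ in $K'$ belong to an interval $I_0\subset I$ which meets $G$. By Lemma \ref{redlim}(b), $Y(b)-Y(a)$ is the limit of the integrals of $g$ over the parts outside $K$ of the $(\lambda,N_k)$-orbits from $a$ to $b$. By (\ref{holder}), these parts have measure at most $C\delta^{1/5}|I_0|$. Hence
\begin{equation}\label{inc}
\|Y(b)-Y(a)\|^2\le C\delta^{1/5}|I_0|\liminf_ke_k(a,b),
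\end{equation}
where $e_k(a,b)$ is the integral of $|g|^2$ over those parts and over $\lambda$. Non-overlapping intervals, on the same or different arcs, give non-overlapping orbits. So their $e_k$ add up to at most $e$. Taking $N=M$ in Lemma \ref{redlim}(b), we also get
\begin{equation}\label{dens}
\mu(I_0\setminus K)\le C\delta^{1/5}|I_0| .
\end{equation}

Step 2: interpolation. Let $(\alpha,\alpha+l)$ be a component of $I\setminus G$. Consider the intervals $[\alpha+4^{-j}l,\alpha+2\cdot4^{-j}l]$, $j\ge2$, and their mirror images at the other end. By (\ref{dens}), at least half of each lies in $K'$. Choose in each a point of $K'$ at which $\|g\|^2$ is at most twice its average over that interval. These points and the points of $G\cap K'$ will be called nodes. Their closure contains $G\cap I$.

Any two nodes $a<b$ lie in an interval $I_0$ which meets $G$ and has length at most $C(b-a)$. By (\ref{inc}),
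\[
\sum_i\frac{\|Y(b_i)-Y(a_i)\|^2}{b_i-a_i}\le Ce
\]
for any non-overlapping intervals between nodes, on all the arcs together. Extend $Y$ from the nodes to their closure by continuity, and then linearly. The extensions belong to $H^1(I;L^2)$, and their Dirichlet integrals add up to at most $Ce$.

Let $\widetilde w$ be the extension of $w$ by the same rule, and put $\widetilde u=-\partial_\lambda\widetilde w$. Then $\widetilde w=w$ almost everywhere on $G$, and
\begin{equation}\label{appr}
\sum_I\int_I\big(\|\partial_\theta\widetilde w-g\|^2+\|\partial_\lambda\widetilde u-g\|^2\big)d\theta\le Ce .
\end{equation}
For the first term, note that the extension of $w-Y$ has derivative $g$ on $G$, and an average of $1_Kg$ between consecutive nodes. For the second, use the choice of the nodes: the distance between consecutive nodes is comparable to the intervals from which they were chosen.

\medskip
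Step 3: the vertices. Since $\widetilde w\in H^1(I;L^2)\cap L^2(I;H^2)$, the function $\widetilde u$ is continuous on the closed arc with values in $L^2$. Suppose the $(\lambda,M)$-orbit passes from an arc $I$ to an arc $I'$ for all $\lambda$ in an interval. Apply the argument of Step 1 to nodes $a\in I$ and $b\in I'$ tending to the vertex. The orbits from $a$ to $b$ have length tending to zero, uniformly in $k$. So the two traces of $\widetilde w$ agree on that interval of levels, and hence so do the traces of $\widetilde u$.

Take $\varphi\in C_0^\infty(-\Lambda,\Lambda)$ equal to one on $[-\Lambda/2,\Lambda/2]$, with $0\le\varphi\le1$ and $|\varphi'|\le4/\Lambda$. Put
\[
Q(\theta)=1_{\{|\pi\theta|<3L\}}\int\varphi(\lambda)F(\widetilde u(\theta,\lambda))\,d\lambda .
\]
At every vertex, the sum of $Q$ over the incoming arcs equals its sum over the outgoing arcs. The values of $\widetilde u(\theta)$ are convex combinations of values of $u$ at nodes, which by (\ref{holder}) lie within $C\delta^{1/100}$ of $\pi\theta$. So $Q$ vanishes near $\partial B_{3L}$, and is absolutely continuous on each arc. Where $|\pi\theta|<3L$, mollification in $\theta$ gives
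\[
Q'=\int\big(\varphi F''(\widetilde u)[\partial_\lambda\widetilde u,\partial_\theta\widetilde w]+\varphi'F'(\widetilde u)\cdot\partial_\theta\widetilde w\big)d\lambda .
\]

Step 4: the limit. We have $\sum_I\int_IQ'=0$. Let $\delta\to0$ and use (\ref{appr}). The set $\Sigma'$ lies in $\Sigma_\Lambda$, and contains all loops meeting $B_{3L}$ of diameter greater than $\Lambda^{-4/3}$. Therefore the absolute value of the integral in the lemma is at most
\[
C\iint_{\mathcal Z_\Lambda}|g|^2+C\Big(\frac{\mu(\Sigma_\Lambda\cap\pi^{-1}B_{3L})}\Lambda\Big)^{1/2}\Big(\iint_{\pi^{-1}B_{3L}\times\R}|g|^2\Big)^{1/2}.
\]
Here $\mathcal Z_\Lambda$ is the part of $\pi^{-1}B_{3L}\times\R$ where $|\lambda|>\Lambda/2$ or the loop has diameter at most $\Lambda^{-4/3}$, and $C$ does not depend on $\Lambda$. By (A) and (\ref{size}), both terms tend to zero almost surely along $\Lambda=2^j$. \qed

\begin{lemma}\label{liou}
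If there is a solution with slopes $(0,q)$, then $q=0$.
\end{lemma}

\noindent{\bf Proof:} Call this solution $w^3$. By Lemmas \ref{mom} and \ref{exist}, there are solutions $w^1,w^2$ whose first slopes are the coordinate vectors. We use them to build a cutoff. Let $\chi\ge0$ be smooth, equal to one on $B_{3/2}$ and supported in $B_2$. Put
\[
F(\xi)=\chi(\xi_1/L,\xi_2/L)\,\xi_3^2 .
\]
Fix $s\in(0,1/10)$. By (C), with probability tending to one as $L\to\infty$, we have $|u-(\pi,0)|\le sL$ over $B_{4L}$. On this event Lemma \ref{chain} applies. Every term of $F''$ containing a derivative of $\chi$ is $O(s)$, so
\[
\iint_{\pi^{-1}B_L\times\R}(g^3)^2\le Cs\iint_{\pi^{-1}B_{3L}\times\R}|g|^2 .
\]
Divide by $L^2$, use (A) and the ergodic theorem, and let $s\to0$. We find that $g^3=0$. Thus $u^3$ and $v^3$ do not depend on $\lambda$, and $w^3=v^3-\lambda u^3$.

Consider a loop, and apply Lemma \ref{redlim} with $\Lambda=1$ in a large disc. For $\lambda$ close to zero, the $(\lambda,M)$-orbit follows the loop. By (B), $w^3(a,\lambda)=w^3(b,\lambda)$ for almost all such $\lambda$ and almost all $a,b\in K$ on the loop. Hence $v^3(a)=v^3(b)$. Letting $\delta\to0$, we see that $v^3$ is almost everywhere constant on each loop.

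By the Russo--Seymour--Welsh estimates, with probability bounded below some loop in $B_{2L}$ surrounds $B_L$. The oscillation of $q\cdot\pi$ on it is at least $2|q|L$. This contradicts (C) unless $q=0$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}:} By Lemma \ref{mom}, $d(\eps)$ stays in a compact subset of $(0,\infty)$. Let $d$ and $d'$ be two limit points, possibly for different laws of $\omega_0$. Lemma \ref{exist} gives solutions with slopes $(p,dJp)$ and $(p,d'Jp)$, both functions of the same network $S$. Their difference has slopes $(0,(d-d')Jp)$, so $d=d'$ by Lemma \ref{liou}. Thus $d(\eps)\to c_*$, where $c_*$ is the unique number for which a solution with slopes $(p,c_*Jp)$ exists. Finally, $h=\varrho^{-7/13}(m\eps)^{3/13}$. \qed

\section{Proof of the Technical Lemmas}\label{s6}

{\bf Proof of Lemma \ref{conv}:} The four-arm exponent exceeds $1$ and the six-arm exponent exceeds $2$. So by (P1), almost surely a fixed circle contains no double point of the limiting loops, and there are no triple points.

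Take a joint subsequential limit of the loops and of the parametrized chordal interfaces, in all rational discs and with endpoints at all rational angles. Given a point of a limiting loop, choose a small rational disc around it. The excursion of the approximating loop in this disc has endpoints converging, along a subsequence, to distinct points of the circle. Choose a chordal interface whose endpoints separate these two points. The black side of the excursion touches the black boundary arc, and its white side touches the white arc. So the excursion is part of the chordal interface. By (P4), the lengths of its subarcs converge to the fixed multiple of their Minkowski contents. Finitely many such excursions cover the loop. This identifies the limit and gives (a).

Given the signs, the values $|\psi(x)|$ are independent, and $|\psi(x)|\le s$ has probability $(2s+o(1))\eta^{3/4}$. By (P3), the important sites with these values converge to the Poisson process of saddles. The four critical arms give two passages through each saddle, and there is no third one. Hence the passage times converge.

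A site is black exactly when its two strands lie to the right of each other. This can be read from the cyclic order of their four endpoints on a small rational circle, and these endpoints stay distinct in the limit. This gives (b). Flipping a site with four but not six arms exchanges the two connections between its arms, which gives (c). The coupling is provided by Skorokhod's theorem.

The loops contained in a disc, with the saddles between them, are a limit of functions of the sites in that disc. These data are independent for disjoint discs, and they generate $S$ as the disc grows. So $S$ is mixing. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{hold}:} Divide the plane into squares of side $r=R^{4/3}$. Call a square bad if a piece of a critical interface of length less than $\iota r^{7/4}$ joins it to the boundary of the tripled square. Apply Lemma \ref{conv}(a) with mesh $\eta/r$. Since the limiting loops are continuous and locally finite, the probability of being bad is as small as we wish for small $\iota$ and $\eta/r$.

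Badness has finite range of dependence. Let $n=\lfloor R/3r\rfloor$. If $\iota$ is a small absolute constant, the Peierls argument shows that, outside an event of probability $C_Lr^{-2}e^{-n}$, at most half of the squares of any connected set of $n$ squares meeting $B_L$ are bad. A piece of diameter $R$ meets such a set and leaves each of the tripled squares. Its length is thus at least $cn\iota r^{7/4}\ge c_0R^2$. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{red}:} Only grey sites in $B_{L+1}$ are considered. Let $\rho(y)$ be the least dyadic number $t\ge10\eta$ such that in no coloring does $y$ have four arms to distance $t$.

\medskip
Step 1: a moment bound. Let $x_1,\dots,x_k$ be distinct sites, let $1\ge r_1\ge\dots\ge r_k\ge\eta$, and put $s_i=\min(r_i,\min_{l<i}|x_i-x_l|)$. Then
\begin{equation}\label{kpt}
\mathbf P\{x_i\text{ is grey and }\rho(x_i)\ge r_i\text{ for all }i\}\le C_k\prod_i\eta^2s_i^{-5/4}.
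\end{equation}
To see this, arrange the numbers $\eta,r_i,|x_i-x_l|$ in increasing order. For consecutive $t<t'$ with $t'>100t$, and each $i$ with $s_i\ge t'$, consider the annulus around $x_i$ with radii $10t$ and $t'/10$. These annuli are separated from each other and from all the $x_l$. Each is crossed four times in some coloring. Independence and (P1) give (\ref{kpt}).

In the same way, $k$ distinct triangles have two arms to the distances $r_i$ with probability at most $C_k\prod(\eta/s_i)^{1/4}$. We sum both bounds starting with $x_k$, using
\begin{equation}\label{sum}
\sum_{x_k\in B(z,R)}\eta^2s_k^{-\alpha}\le C_kR^2\min(R,r_k)^{-\alpha},\qquad R\ge\eta,\quad \alpha\in\{1/4,5/4\}.
\end{equation}
It follows that three events have probability tending to one as $\delta\to0$, uniformly in small $\eps$:

(i) For $t\le\delta$, every disc of radius $t^{3/4}$ contains at most six grey sites with $\rho\ge t$.

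(ii) For $\eta\le t\le\delta^{1/2}$, in every disc of radius $4t$ meeting $B_{L+2}$ the triangles with two arms to distance $t$ have length at most $Ct^{1.7}$.

(iii) The sum of $\rho(y)^{1.275}$ over the grey sites with $\rho(y)<\delta$ is at most $\delta^{1/45}$.

Indeed, at a dyadic scale $t$, (i) fails with probability at most $Ct^{-3/2}(t^{1/4})^7=Ct^{1/4}$. The $k$-th moment of the length in (ii) is at most $C_kt^{7k/4}$, so (ii) fails at that scale with probability at most $C_kt^{-2+k/20}$; take $k=60$. The sum in (iii) has mean at most $C\delta^{1/40}$.

\medskip
Step 2: the marked sites. A {\it chain} is a sequence of distinct grey sites $x_0,\dots,x_k$ with
\[
\rho(x_0)\ge\delta,\qquad \rho(x_i)<\delta\ \text{ and }\ |x_i-x_{i-1}|\le2\rho(x_i)^{3/4}\quad(1\le i\le k).
\]
Mark all sites that belong to a chain. The expected number of chains with $\rho(x_i)=r_i$ for $1\le i\le k$ is at most
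\[
C_k\,\delta^{-5/4}\prod_{i=1}^kr_i^{1/4}.
\]
To prove this, use (\ref{kpt}) and sum first over the point with the smallest $r_i$, which lies within $2r_i^{3/4}$ of its predecessor. By (\ref{sum}) this gives a factor $Cr_i^{1/4}$. The other points satisfy the same distance conditions with $4$ in place of $2$, and we continue by induction.

Hence a chain with $k=6$ exists with probability at most $C\delta^{1/4}$. A chain with $k\le5$ containing a site with $\rho<r_0$ exists with probability at most $C_\delta r_0^{1/4}$. So for a small $r_0$, with high probability all marked sites have $\rho\ge r_0$. By (\ref{kpt}) and (\ref{sum}), two such sites lie within distance $r<r_0/2$ with probability at most $Cr_0^{-5/4}r^{3/4}$. By (P1), some grey site has six arms to distance $r/10$ with probability at most $C\eta^{-5/4}(\eta/r)^{35/12}$, which tends to zero. We discard all these events. The rest of the proof is deterministic.

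\medskip
Step 3: stable and clear triangles. Below, $y$ denotes an unmarked grey site, so that $\rho(y)<\delta$. Put $D_y=B(y,2\rho(y))$. Let $\mathcal U_y$ consist of the star of $y$ and of the triangles which meet $B(y,\rho(y))$ and are joined to this star by an interface in some coloring. A triangle is {\it unstable} if it belongs to some $\mathcal U_y$. It is {\it clear} if its center $z$ satisfies $|z-y|\ge\rho(y)^{3/4}$ for all $y$.

Clear triangles are stable. A marked site is at distance more than $2\rho(y)^{3/4}$ from each $y$, since otherwise $y$ would extend a chain. So the triangles within $10\eta$ of it are clear.

A triangle of $\mathcal U_y$ at distance $t$ from $y$ has two arms to distance $t/2$, unless $t=O(\eta)$. Summing (ii) over dyadic scales, we see that $\mathcal U_y$ has length at most $C\rho(y)^{1.7}$. If $z$ is clear and $D_y$ meets $B(z,3R)$, then
\begin{equation}\label{near}
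\rho(y)^{3/4}\le4R,\qquad\text{and so}\qquad\rho(y)\le4\delta^{1/4}R .
\end{equation}
By (i), at most $CR^2t^{-3/2}$ such sites have $\rho(y)=t$. The unstable length in $B(z,3R)$ is therefore at most $CR^2\sum_{t\le\delta}t^{1/5}$, the sum being over dyadic $t$. The same count in $B_{L+1}$ bounds the total unstable length. The last claim of (b) follows from (ii) with $t=\rho(y)^{3/4}$ and from (iii).

\medskip
Step 4: proof of (c). We claim that for $t\le\delta$ the components of $\bigcup_{\rho(y)\le t}D_y$ have diameter at most $100t$. This is trivial for $t<10\eta$. Suppose it holds for $t^{6/5}$ and fails for $t$. Then some sequence of distinct overlapping discs reaches distance $50t$ from its starting point, and has all centers within $54t<t^{9/10}$ of that point. By (i), at most six of these discs have $\rho>t^{6/5}$. The others form at most seven runs, each of diameter at most $100t^{6/5}\le t$. So the sequence has diameter at most $31t$, a contradiction. Since $\mathcal U_y\subset D_y$, the claim and (\ref{near}) give (c).

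\medskip
Step 5: proof of (d). Change the colors of the unmarked sites one at a time. The pieces of interfaces outside the star of $y$ do not depend on the color of $y$. By the definition of $\rho(y)$, of the pieces attached to the star at most one incoming end and one outgoing end reach distance $\rho(y)$. All other attached pieces lie in $\mathcal U_y$. For either color of $y$, the two long ends, if present, are joined to each other within $\mathcal U_y$.

A path with stable endpoints either contains this connection or avoids it. So the flip only replaces a run of unstable triangles by another one. By (c) the path stays in $B_{L+1/2}$, and sites outside $B_{L+1}$ play no role. This proves (d).

\medskip
Step 6: the rest of (a), and (e). A marked site $x$ has four arms to distance $r$ in some coloring. Cut each at its first stable triangle beyond distance $r/2$, and give the unmarked sites their critical colors. By the argument of Step 5 and by (c), we get four pieces in $B(x,0.7r)$ with the same stable triangles as before. They are therefore disjoint and avoid the star of $x$. No other marked site is near them, so they are critical arms. Here $B(x,r)\subset B_{L+1}$ may be assumed: by (\ref{kpt}), a grey site with $\rho\ge r_0$ lies within $r$ of $\partial B_{L+1}$ with probability at most $Cr\,r_0^{-5/4}$.

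For (e), color all grey sites black, and then turn the unmarked ones white one at a time. Suppose the current black circuit passes through $y$. Its two branches from $y$ to $\partial D_y$ are joined by a black path in $D_y\setminus\{y\}$, since otherwise $y$ would have four arms to distance $\rho(y)$. Reroute the circuit along this path, and extract a simple circuit surrounding the origin. All the circuits obtained lie in the union of the original one and of the components of $\bigcup D_y$ which meet it. By Step 4, they stay within $100\delta$ of it. \qed

\end{document}
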